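\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ii}{{\bf i}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Cl}{T_{\rm Cl}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\sind}{\mbox{\rm s-ind}}

\begin{document}
\title[Stable special Lagrangian cones]{Totally real minimal surfaces in $\mathbb CP^2$ and stable special Lagrangian cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Harvey--Lawson cone is the only stable special Lagrangian cone in $\mathbb C^3$ in the sense of Joyce. No assumption is made on the genus or the symmetry of the link. More precisely, the totally geodesic sphere and the Clifford torus are the only closed minimal Legendrian surfaces in $S^5$ of Legendrian index at most six.
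\end{abstract}
\maketitle

\section*{Introduction}

Among the many minimal surfaces in a sphere, the simplest ones can often be recognized from their second variation. The model is Urbano's theorem of 1990 \cite{U1}: a closed orientable minimal surface in $S^3$ of index at most five is a great sphere or the Clifford torus. Since it holds in every genus, it applies to surfaces whose topology is not known in advance. This is how it enters the proof of the Willmore conjecture by Marques and Neves \cite{MN}.

A totally real (Lagrangian) minimal surface in $\mathbb CP^2$ lifts, on a covering of degree at most three, to a minimal Legendrian surface in $S^5$. The cone over the lift is special Lagrangian in $\mathbb C^3$. The Clifford torus gives the cone of Harvey and Lawson \cite{HL},
$$C_{\rm HL}=\{Z\in\C^3 \;|\; |z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in[0,\infty)\}.$$
A great many other examples are now known. After the work of Sharipov \cite{Sh} and Castro-Urbano \cite{CU}, Ma-Ma \cite{MM} described the tori by finite gap solutions of the Tzitz\'eica equation, and Carberry-McIntosh \cite{CM} found families of them of arbitrarily large dimension. Surfaces of higher genus were constructed by Haskins-Kapouleas \cite{HK}, and embedded ones in $S^5$ by Heller-Ouyang-Pedit \cite{HOP}.

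These cones are the models for singular points of special Lagrangian 3-folds, so one wants to know which of them persist under deformation. For this purpose Joyce \cite{J2,J5} introduced the stability index of a cone. It counts the eigenvalues of the link in $[0,6]$, apart from those which come from locally constant functions, translations and rotations. It is the number of obstructions which the singular point contributes to the deformation problem, and the cone is called stable when it vanishes. The cone $C_{\rm HL}$ is stable, and the natural problem is whether $\C^3$ contains any other stable cone. Stability is also the hypothesis of the recent regularity theory for exact special Lagrangians in \cite{Reg}.

The closest earlier result is due to Haskins \cite[Theorem A]{H}, who proved in 2004 that $C_{\rm HL}$ is the only stable cone whose link is a torus. In higher dimensions there are further stable cones, found by Ohnita \cite{O}. Urbano \cite{U2} treated a different spectral condition, Hamiltonian stability in $\mathbb CP^2$, in genus at most four. Recently the Clifford torus has been characterized among totally real minimal tori in $\mathbb CP^2$ by embeddedness (Luo-Ma-Yin \cite{LMY}) and by its area (Wang-Xie-Zhao \cite{WXZ}). As far as we know, the problem of stable cones has remained open in genus at least two.

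In this paper we solve it in every genus. We shall show that {\it a closed connected minimal Legendrian surface in $S^5$ has at least seven eigenvalues in $(0,6)$, unless it is the totally geodesic sphere or the Clifford torus} (Theorem \ref{main}). Consequently {\it $C_{\rm HL}$ is the only stable special Lagrangian cone in $\C^3$} (Theorem \ref{cone}).

Our test functions are the components of $y\times Ay$, where $y$ is the immersion and $A\in sl(3,\C)$. The use of products of eigenfunctions goes back to Payne-P\'olya-Weinberger \cite{PPW}, and harmonic 1-forms have been used for index estimates, in another way, by Ros \cite{R} and Savo \cite{Sa}. The difficulty here is that the test functions are not orthogonal to the coordinate functions. Their projections depend on the third moments of the surface, which we do not know. We overcome this by choosing $A$ in the kernel of a suitable member of a pencil of skew forms built from these moments.

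Section 1 collects the facts we need about the lifts to $S^5$. In Section 2 we attach a coclosed 1-form to every linear vector field and compute the pairings of these forms. Section 3 is algebraic and provides the matrix $A$. We classify the surfaces of index at most six in Section 4, and the stable cones in Section 5.

\section{Totally real minimal surfaces and their lifts}

On $\C^3$ we use the complex bilinear products $Z\cdot W=\sum z_kw_k$ and $Z\times W$. Thus $(Z\times W)\cdot U=\det(Z,W,U)$, and the Euclidean metric is $\langle Z,W\rangle={\rm Re}(Z\cdot\overline W)$. For a matrix $A$ we put $A^*=\bar A^t$ and $|A|^2=\tr AA^*$.

Let $M$ be a closed connected oriented surface and let $y:M\to S^5$ be an immersion. We give $M$ the induced metric. For a positive local orthonormal frame $E_1,E_2$ we write $e_0=y$ and $e_j=dy(E_j)$, $j=1,2$.

\begin{defn}
The immersion $y$ is called {\it special Legendrian} if $(e_0,e_1,e_2)\in SU(3)$ at every point.
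\end{defn}

This says that the cone over $y$ is special Lagrangian. Every minimal Legendrian immersion becomes special Legendrian after multiplication by a constant of modulus one. These immersions are the horizontal lifts of the totally real minimal surfaces in $\mathbb CP^2$; see \cite[\S2.1]{HOP}. From now on $y$ is special Legendrian. Its structure equation is
\begin{equation}\label{gauss}
\nabla dy(E_j,E_k)=-\delta_{jk}\,y+\ii\sum_{l=1}^2h_{jkl}\,e_l,
\end{equation}
where $h$ is real, totally symmetric and trace free. Write the metric as $2e^\omega dzd\bar z$ in a complex coordinate, and let $\psi\,dz^3$ be the cubic Hopf differential. Then by \cite[\S1]{MM}
\begin{equation}\label{tz}
\omega_{z\bar z}=e^{-2\omega}|\psi|^2-e^\omega,\qquad \psi_{\bar z}=0,
\end{equation}
and $(\omega,\psi)$ determines $y$ locally up to $SU(3)$. The Gauss curvature is $K=-e^{-\omega}\omega_{z\bar z}$.

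Throughout the paper, {\it $\int$ denotes the integral over $M$ divided by the area of $M$}, both for functions and for 2-forms, and $\|\cdot\|$ is the corresponding $L^2$ norm.

Since the frame is unitary, \eqref{gauss} gives
\begin{equation}\label{eig}
\Delta y_j=-2y_j,\qquad \Delta(y_j\bar y_k)=-6y_j\bar y_k+2\delta_{jk}.
\end{equation}
Eigenfunctions with different eigenvalues are orthogonal, so that
\begin{equation}\label{mom}
\int y_j\bar y_k=\frac13\delta_{jk},\qquad
\int y_iy_j\bar y_k=\int y_i\bar y_j\bar y_k=0.
\end{equation}

\begin{defn}
The {\it Legendrian index} $\ind(y)$ is the number of eigenvalues of $-\Delta$ in the open interval $(0,6)$, counted with multiplicity.
\end{defn}

This is the index of the area with respect to Legendrian variations \cite{H}. If $y$ is totally geodesic, then $M$ is a great sphere and $\ind(y)=3$. The {\it Clifford torus} $\Cl=C_{\rm HL}\cap S^5$ is flat and equilateral, with eigenvalues
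\begin{equation}\label{spec}
2(a^2-ab+b^2),\qquad (a,b)\in{\mathbb Z}^2.
\end{equation}
Its first two positive eigenvalues are $2$ and $6$, each of multiplicity six. Hence its index is $6$.

\begin{lemma}\label{full}
Suppose that $y$ is not totally geodesic.
\begin{itemize}
\item[i)] The six functions $y_j,\bar y_j$ are linearly independent. In particular $\ind(y)\ge6$.
\item[ii)] If $\varphi$ is a complex valued 2-form on $\C^3=\R^6$ with constant coefficients and $\varphi(y,dy)=0$, then $\varphi$ is a multiple of the K\"ahler form.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ be a nonempty connected open set on which $h\ne0$. On $U$ the vectors
$$(h_{111},h_{112}),\qquad (h_{121},h_{122})=(h_{112},-h_{111})$$
are independent. Let $N:U\to\C^3$ be orthogonal to $y,e_1,e_2$ for $\langle\,,\rangle$, and suppose that $\langle dN(E_j),e_k\rangle$ is skew in $j,k$. This expression equals $-\langle N,\nabla dy(E_j,E_k)\rangle$, which is symmetric, so it vanishes. By \eqref{gauss}, $N$ is then orthogonal to $\ii e_1$ and $\ii e_2$. Therefore $N=\rho\,\ii y$ with a real function $\rho$.

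If $y(U)$ lay in a real linear hyperplane, we could take for $N$ its constant unit normal, and $y$ would be constant on $U$. Hence $y(U)$ spans $\R^6$, which proves i).

For ii) we may assume that $\varphi$ is real, say $\varphi=\langle S\,\cdot,\cdot\rangle$ with $S$ real linear and skew. Taking $N=Sy$ we get $-\ii Sy=\rho y$ on $U$. The continuous function $\rho$ takes its values in the spectrum of $-\ii S$, so it is constant. Since $y(U)$ spans $\R^6$, we have $S=\rho\,\ii$.
\end{proof}

\begin{lemma}\label{flat}
If $K\equiv0$ and $\ind(y)\le6$, then up to $SU(3)$ the map $y$ is an embedding onto $\Cl$.
\end{lemma}

\begin{proof}
By \eqref{tz} we have $|\psi|^2=e^{3\omega}$. So we can choose a local coordinate with $\psi=-1$, and then $\omega=0$. The same holds on $\Cl$. After applying an element of $SU(3)$, an open subset of $M$ is therefore mapped into $\Cl$. By analyticity $y(M)\subset\Cl$, and $y$ is a covering of $\Cl$.

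The eigenvalues \eqref{spec} are the squared lengths of the vectors in a hexagonal lattice $\Gamma\subset\R^2$. Those of $M$ come in the same way from a lattice $\Gamma'\supset\Gamma$, in which $\Gamma$ has index equal to the degree of the covering. Every point of $\R^2$ has squared distance at most $2/3$ from $\Gamma$. If $\Gamma'\ne\Gamma$, then $M$ has an eigenvalue in $(0,2/3]$ in addition to the eigenvalue $2$ of multiplicity at least six. This contradicts $\ind(y)\le6$.
\end{proof}

\section{One-forms of linear vector fields}

By a {\it linear field} we mean a map
$$v=Ay+C\bar y:M\to\C^3,$$
given together with the constant complex matrices $A$ and $C$. We associate with it a function and two 1-forms,
$$f_v=v\cdot\bar y,\qquad \alpha_v=v\cdot d\bar y,$$
$$\kappa_v=\alpha_v-\frac12df_v=\frac12\,(v\cdot d\bar y-dv\cdot\bar y).$$
All three are complex linear in $v$. The first two are the components of $v$ in the moving frame:
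\begin{equation}\label{comp}
v=f_v\,y+\alpha_v(E_1)\,e_1+\alpha_v(E_2)\,e_2 .
\end{equation}
Since the frame has determinant one, any two linear fields satisfy
\begin{equation}\label{det}
(\alpha_v\wedge\alpha_w)(E_1,E_2)=\det(y,v,w).
\end{equation}

The form $\kappa_v$ is coclosed, because $v\cdot\Delta\bar y=\Delta v\cdot\bar y$. This is the usual conservation law for harmonic maps into a sphere. We write its Hodge decomposition as
$$\kappa_v=\eta_v+\gamma_v,$$
with $\eta_v$ harmonic and $\gamma_v$ coexact. Then \eqref{comp} gives
\begin{equation}\label{norm}
\|v\|^2=\|f_v\|^2+\frac14\|df_v\|^2+\|\eta_v\|^2+\|\gamma_v\|^2 .
\end{equation}

Let us see how these forms depend on $A$ and $C$. Directly from the definitions,
\begin{equation}\label{conj}
\overline{f_{Ay}}=f_{A^*y},\qquad \overline{\kappa_{Ay}}=-\kappa_{A^*y}.
\end{equation}
In a special unitary frame we have
\begin{equation}\label{cross}
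y\times e_1=\bar e_2,\qquad y\times e_2=-\bar e_1,
\end{equation}
that is, $\bar y\times d\bar y=-*dy$. Writing $\frac12(C-C^t)Z=c\times Z$, we find
\begin{equation}\label{coex}
\kappa_{C\bar y}=(c\times\bar y)\cdot d\bar y=-*d(c\cdot y).
\end{equation}
This form is coexact. Hence $\eta_v$ depends only on $A$, and by \eqref{conj} it is purely imaginary when $A$ is Hermitian.

\begin{lemma}\label{skew}
For all matrices $A,B$ we have
$$\int\kappa_{Ay}\wedge df_{By}=\int df_{Ay}\wedge\kappa_{By}.$$
\end{lemma}

\begin{proof}
By polarization it is enough to show that $\int df\wedge\alpha=0$, where $f=f_{Ay}$ and $\alpha=\alpha_{Ay}$. Adding a scalar matrix to $A$ changes neither $df$ nor $\alpha$, so we may assume $\tr A=0$. Put $a_{pq}=Ae_q\cdot\bar e_p$ for $p,q=0,1,2$. Then
$$f=a_{00},\quad \alpha(E_j)=a_{j0},\quad df(E_j)=a_{0j}+a_{j0},\quad
d\alpha(E_1,E_2)=a_{21}-a_{12}.$$
The last formula, applied to $A^2$, gives
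$$d\alpha_{A^2y}(E_1,E_2)=a_{01}a_{20}-a_{02}a_{10}+(a_{11}+a_{22})(a_{21}-a_{12}).$$
Since $a_{11}+a_{22}=-f$, this means
$$d\alpha_{A^2y}=df\wedge\alpha-f\,d\alpha=2\,df\wedge\alpha-d(f\alpha).$$
So $df\wedge\alpha$ is exact.
\end{proof}

We now introduce two skew complex bilinear forms on matrices:
\begin{equation}\label{Om}
\Omega(A,B)=\int\det(y,Ay,By),\qquad
\Omega^*(A,B)=\overline{\Omega(A^*,B^*)}.
\end{equation}
Both vanish if one argument is a scalar matrix, so they are determined by their restrictions to $sl(3,\C)$. Their sum and their difference separate the two parts of $\kappa_v$.

\begin{proposition}\label{pair}
Let $v=Ay+C\bar y$ and $w=By+D\bar y$. Then
\begin{eqnarray}
\int\eta_v\wedge\eta_w&=&\frac12\,(\Omega+\Omega^*)(A,B),\label{p1}\\
\int\gamma_v\wedge df_w&=&\frac12\,(\Omega-\Omega^*)(A,B).\label{p2}
\end{eqnarray}
\end{proposition}

\begin{proof}
By the orthogonality of the Hodge decomposition, the left hand sides equal $\int\kappa_v\wedge\kappa_w$ and $\int\kappa_v\wedge df_w$ respectively.

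Suppose first that $C=D=0$. From \eqref{det} and Lemma \ref{skew} we get
$$\Omega(A,B)=\int\Big(\kappa_v+\frac12df_v\Big)\wedge\Big(\kappa_w+\frac12df_w\Big)
=\int\kappa_v\wedge\kappa_w+\int\kappa_v\wedge df_w .$$
Apply this to $A^*,B^*$ and take complex conjugates. By \eqref{conj},
$$\Omega^*(A,B)=\int\kappa_v\wedge\kappa_w-\int\kappa_v\wedge df_w .$$
Both formulas follow in this case.

We have seen that the left hand side of \eqref{p1} is independent of $C$ and $D$. It remains to check the same for \eqref{p2}. By \eqref{coex} and \eqref{eig}, the integral $\int\kappa_{C\bar y}\wedge df_w$ is a multiple of $\int(c\cdot y)f_w$, which vanishes by \eqref{mom}. Next, $f_{D\bar y}$ depends only on the symmetric part of $D$, and for symmetric $D$ we have $df_{D\bar y}=2\alpha_{D\bar y}$. Hence by \eqref{det} and \eqref{mom},
$$\int\kappa_{Ay}\wedge df_{D\bar y}=\int\alpha_{Ay}\wedge df_{D\bar y}
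=2\int\det(y,Ay,D\bar y)=0.$$
This completes the proof.
\end{proof}

\section{A pencil of skew forms}

In this section we look for degenerate members of the pencil $\Omega^*-\zeta\Omega$ on the eight-dimensional space $sl(3,\C)$. For a totally symmetric complex tensor $T=(T_{ijk})$ put
$$\Omega_T(A,B)=\sum\epsilon_{ijk}A_{jm}B_{kn}T_{imn},\qquad
\Omega'_T(A,B)=\Omega_T(A^t,B^t).$$
If $T_{ijk}=\int y_iy_jy_k$, then \eqref{Om} reads
\begin{equation}\label{OT}
\Omega=\Omega_T,\qquad \Omega^*=\Omega'_{\overline T}.
\end{equation}
We fix a basis of $sl(3,\C)$ and denote by $\Pf$ the Pfaffian in this basis. It is a homogeneous polynomial of degree four which vanishes exactly on the degenerate skew forms. Pulling a form back by a linear map multiplies its Pfaffian by the determinant of the map.

\begin{lemma}\label{middle}
The coefficient of $\zeta^2$ in $p(\zeta)=\Pf(\Omega^*-\zeta\Omega)$ is zero.
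\end{lemma}

\begin{proof}
For two independent symmetric tensors $T,S$ let $F(T,S)$ be the part of $\Pf(\Omega_T+\Omega'_S)$ of degree two in $T$ and degree two in $S$. By \eqref{OT} it suffices to show that $F\equiv0$.

The transposition $A\mapsto A^t$ has determinant $-1$ on $sl(3,\C)$, since the skew matrices form a space of dimension three. It pulls $\Omega_T+\Omega'_S$ back to $\Omega_S+\Omega'_T$. Therefore
\begin{equation}\label{odd}
F(S,T)=-F(T,S).
\end{equation}

On the other hand, let $g\in GL(3,\C)$ act on the three indices of $T$ by $g$, and on those of $S$ by $(g^t)^{-1}$. If $\det g=1$, both $\Omega_T$ and $\Omega'_S$ are replaced by their pullbacks under $A\mapsto g^{-1}Ag$, a map of determinant one. Scalar matrices also preserve $F$, because its two degrees are equal. So $F$ is $GL(3,\C)$-invariant. By the first fundamental theorem of invariant theory \cite{W}, it is a linear combination of complete contractions, in which each index of a factor $T$ is paired with an index of a factor $S$. As $T$ and $S$ are symmetric, there are just two of these:
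$$\Big(\sum T_{ijk}S_{ijk}\Big)^2,\qquad \sum T_{ijk}S_{ijl}T_{mnl}S_{mnk}.$$
Both are unchanged when $T$ and $S$ are exchanged. Together with \eqref{odd} this gives $F\equiv0$.
\end{proof}

\begin{proposition}\label{root}
There is a nonzero $A\in sl(3,\C)$ with one of the following properties:
\begin{itemize}
\item[(a)] $\Omega(A,\cdot)=0$;
\item[(b)] $\Omega^*(A,\cdot)=\zeta\,\Omega(A,\cdot)$ for some $\zeta$ with ${\rm Re}\,\zeta\ge0$ and $|\zeta|\ge1$, and $A$ is Hermitian if $\zeta=1$.
\end{itemize}
\end{proposition}

\begin{proof}
If $\Omega$ is degenerate on $sl(3,\C)$, we have (a). Otherwise $\Omega^*$ is nondegenerate too, so $p$ has degree four and $p(0)\ne0$.

If all roots of $p$ had negative real part, the same would hold for $p''$ by the Gauss--Lucas theorem. But $p''(0)=0$ by Lemma \ref{middle}. So there is a root $\zeta\ne0$ with ${\rm Re}\,\zeta\ge0$, and a nonzero $A$ with $\Omega^*(A,\cdot)=\zeta\,\Omega(A,\cdot)$. Conjugating this equation we obtain
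$$\Omega^*(A^*,\cdot)=\bar\zeta^{-1}\,\Omega(A^*,\cdot).$$
If $|\zeta|<1$, we replace $(A,\zeta)$ by $(A^*,\bar\zeta^{-1})$. If $\zeta=1$, we replace $A$ by a nonzero one of the matrices $A+A^*$ and $\ii(A-A^*)$.
\end{proof}

The numbers $\zeta$ which occur in (b) satisfy
\begin{equation}\label{zeta}
\frac12|1+\zeta|+\frac14|1-\zeta|\ge1,\quad\mbox{with equality only for }\zeta=1.
\end{equation}
Indeed, put $r=|1+\zeta|$ and $s=|1-\zeta|$. Then $r\ge s$ and $r^2+s^2=2+2|\zeta|^2\ge4$, whence
$$\Big(r+\frac s2\Big)^2\ge r^2+\frac54s^2\ge4+\frac14s^2 .$$

\section{Surfaces of Legendrian index at most six}

For $A\in sl(3,\C)$ we consider the vector valued test function
$$X=y\times Ay .$$

\begin{lemma}\label{energy}
We have $\|dX\|^2-6\|X\|^2=-4\|\kappa_{Ay}\|^2$.
\end{lemma}

\begin{proof}
Write $f,\alpha,\kappa$ for $f_{Ay},\alpha_{Ay},\kappa_{Ay}$. Since $A$ is traceless, \eqref{eig} gives $\|df\|^2=6\|f\|^2$. By \eqref{comp} and \eqref{cross} we have $|X|=|\alpha|$. With \eqref{mom} and \eqref{norm} this yields
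\begin{equation}\label{two}
\|X\|^2=\frac32\|f\|^2+\|\kappa\|^2,\qquad
\frac13|A|^2=\|Ay\|^2=\frac52\|f\|^2+\|\kappa\|^2 .
\end{equation}

At a point of $M$ consider the complex linear map $L(Z)=Z\times Ay+y\times AZ$. It satisfies $L(y)=2X$ and $L(e_j)=dX(E_j)$. We compute its norm in the moving frame and in the standard basis $\varepsilon_1,\varepsilon_2,\varepsilon_3$, and integrate using \eqref{mom}:
\begin{eqnarray*}
\|dX\|^2+4\|X\|^2&=&\frac13\sum_{k,l}|\varepsilon_k\times A\varepsilon_l+\varepsilon_l\times A\varepsilon_k|^2\\
&=&\frac13\big(6|A|^2-2|\tr A|^2\big)\ =\ 2|A|^2 .
\end{eqnarray*}
Thus $\|dX\|^2-6\|X\|^2=2|A|^2-10\|X\|^2$, and this equals $-4\|\kappa\|^2$ by \eqref{two}.
\end{proof}

When the index is six, this negative quantity has to be accounted for by the constants and the coordinate functions. We express this in terms of linear fields.

\begin{proposition}\label{test}
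Suppose that $y$ is not totally geodesic and $\ind(y)\le6$. For every $A\in sl(3,\C)$ there are linear fields $v=Ay+C\bar y$ and $w=By+D\bar y$ such that
\begin{equation}\label{key}
\|\kappa_v\|\le\|w\|,\qquad \Omega(A,B)=\|w\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{full} i), the only eigenvalue in $(0,6)$ is $2$, and its complex eigenspace is spanned by the $y_j$ and $\bar y_j$. Let $P$ be the orthogonal projection onto this space, applied to each component, and let $m=\int X\in\C^3$. The eigenfunction expansion of $X$ gives
$$\|dX\|^2-6\|X\|^2\ge-6|m|^2-4\|PX\|^2 .$$
By Lemma \ref{energy} this becomes
\begin{equation}\label{st}
\|\kappa_{Ay}\|^2-\frac32|m|^2\le\|PX\|^2 .
\end{equation}

Put $w=\overline{PX}$. This is a linear field, say $w=By+D\bar y$, and by \eqref{mom}
$$\|w\|^2=\int X\cdot w=\int\det(y,Ay,By+D\bar y)=\Omega(A,B).$$

Next put $v=Ay+c\times\bar y$ with $c=-\frac32m$. Then $f_v=f_{Ay}$. Since $Ay\cdot(\bar c\times y)=\bar c\cdot X$, it follows from \eqref{norm} and \eqref{mom} that
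$$\|\kappa_v\|^2-\|\kappa_{Ay}\|^2=\|v\|^2-\|Ay\|^2
=2\,{\rm Re}(\bar c\cdot m)+\frac23|c|^2=-\frac32|m|^2 .$$
So the left hand side of \eqref{st} is $\|\kappa_v\|^2$.
\end{proof}

One more lemma is needed for the case of equality.

\begin{lemma}\label{tangent}
Let $V$ be the vector field dual to a nonzero real harmonic 1-form on $M$. If $dy(V)$ is a linear field, then $K\equiv0$.
\end{lemma}

\begin{proof}
Put $u=dy(V)$. By the Bochner formula,
$$\tr\nabla^2V=KV,\qquad \tr\nabla^2dy=d\Delta y+K\,dy=(K-2)\,dy .$$
Therefore
$$\Delta u=(2K-2)\,u+2\sum_j\nabla dy(E_j,\nabla_{E_j}V).$$
The last sum is normal to the surface in $\R^6$, while $u$ is tangent. A linear field satisfies $\Delta u=-2u$, so $KV=0$. The zeros of $V$ are isolated, and the lemma follows.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $y:M\to S^5$ be a special Legendrian immersion of a closed connected surface of any genus. If $\ind(y)\le6$, then $y$ is an embedding, and its image is either a totally geodesic sphere or, up to $SU(3)$, the Clifford torus $\Cl$.
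\end{theorem}

\begin{proof}
Assume that $y$ is not totally geodesic. Choose $A\ne0$ by Proposition \ref{root}, and then $v$ and $w$ by Proposition \ref{test}.

We claim that $\kappa_v\not\equiv0$. By its definition $\kappa_v=\varphi(y,dy)$, where
$$\varphi=\frac12\sum_{j,k}\big(A_{jk}\,dz_k\wedge d\bar z_j+C_{jk}\,d\bar z_k\wedge d\bar z_j\big).$$
If $\kappa_v$ vanished, Lemma \ref{full} ii) would force $A$ to be a scalar matrix. This is impossible, since $A$ is traceless and nonzero.

By \eqref{key} we conclude that $\|w\|>0$ and $\Omega(A,B)\ne0$. So we are in case (b) of Proposition \ref{root}, and Proposition \ref{pair} gives
\begin{equation}\label{both}
\int\eta_v\wedge\eta_w=\frac{1+\zeta}2\,\|w\|^2,\qquad
\int\gamma_v\wedge df_w=\frac{1-\zeta}2\,\|w\|^2 .
\end{equation}
We apply the Cauchy--Schwarz inequality twice, and then use \eqref{key} and \eqref{norm}:
\begin{align*}
\Big(\frac12|1+\zeta|+\frac14|1-\zeta|\Big)\|w\|^2
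&\le\|\eta_v\|\,\|\eta_w\|+\frac12\|\gamma_v\|\,\|df_w\|\\
&\le\|\kappa_v\|\Big(\|\eta_w\|^2+\frac14\|df_w\|^2\Big)^{1/2}\\
&\le\|w\|\Big(\|w\|^2-\|f_w\|^2-\|\gamma_w\|^2\Big)^{1/2}.
\end{align*}
In view of \eqref{zeta}, this is possible only if
$$\zeta=1,\qquad f_w=0,\qquad \gamma_w=0 .$$
In particular $\alpha_w=\eta_w$ and $\|\eta_w\|=\|w\|$. Moreover $A$ is Hermitian, so that $\eta_v$ is purely imaginary.

Now \eqref{both} reads $\int\eta_v\wedge\eta_w=\|w\|^2$, while $\|\eta_v\|\le\|w\|=\|\eta_w\|$. Thus equality holds in the Cauchy--Schwarz inequality, and $\eta_w$ is a constant multiple of $*\bar\eta_v$. Hence $\alpha_w=\lambda\theta$, where $\theta$ is a nonzero real harmonic 1-form and $\lambda$ is a nonzero complex number. If $V$ is dual to $\theta$, then \eqref{comp} shows that
$$dy(V)=\lambda^{-1}w,$$
which is a linear field. By Lemma \ref{tangent} the surface is flat, and by Lemma \ref{flat} it is the Clifford torus.
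\end{proof}

In terms of surfaces in $\mathbb CP^2$ we obtain

\begin{corollary}
Let $x$ be a totally real minimal immersion of a closed connected oriented surface into $\mathbb CP^2$, whose image is congruent neither to $\R P^2$ nor to the Clifford torus. Then the eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ of every closed connected Legendrian lift of $x$ satisfy $\lambda_7<6$.
\end{corollary}

\section{Stable special Lagrangian cones}

Let $\mathcal C\subset\C^3$ be a special Lagrangian cone with an isolated singularity at the origin. This means that $\mathcal C$ is not a plane and that its link $\Sigma=\mathcal C\cap S^5$ is a smooth closed surface, possibly disconnected. Let $G\subset SU(3)$ be the stabilizer of $\mathcal C$. Denote by $N(\Sigma)$ the number of eigenvalues of $-\Delta$ on $\Sigma$ in $[0,6]$, counted with multiplicity.

\begin{defn}[Joyce \cite{J2,J5}]
The {\it stability index} of $\mathcal C$ is
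$$\sind(\mathcal C)=N(\Sigma)-b^0(\Sigma)-14+\dim G .$$
The cone is called {\it stable} if $\sind(\mathcal C)=0$.
\end{defn}

Let $\ind(\Sigma)$ be the sum of the Legendrian indices of the components of $\Sigma$, and let $\nu$ be the multiplicity of the eigenvalue $6$. Then
\begin{equation}\label{split}
\sind(\mathcal C)=\big(\ind(\Sigma)-6\big)+\big(\nu-8+\dim G\big).
\end{equation}
As is well known, both terms are nonnegative. For the first, a totally geodesic component has index $3$, any other component has index at least $6$ by Lemma \ref{full}, and $\Sigma$ is not a single great sphere. For the second, the functions $f_{Ay}$ with $A$ traceless and Hermitian have eigenvalue $6$. If such a function vanishes, then $\alpha_{Ay}=\kappa_{Ay}$ is purely imaginary. By \eqref{comp} the field $\ii Ay$ is then tangent to $\Sigma$, so that $\ii A$ lies in the Lie algebra of $G$. Hence $\nu\ge8-\dim G$.

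\begin{theorem}\label{cone}
A special Lagrangian cone in $\C^3$ with an isolated singularity is stable if and only if it is $SU(3)$-equivalent to the Harvey--Lawson cone $C_{\rm HL}$.
\end{theorem}

\begin{proof}
For $C_{\rm HL}$ we have $\ind(\Sigma)=\nu=6$ by \eqref{spec}, and $\dim G=2$. So this cone is stable.

Conversely, let $\mathcal C$ be stable. By \eqref{split} we have $\ind(\Sigma)=6$ and $\nu\le8$. If $\Sigma$ were disconnected, it would consist of exactly two great spheres, and then $\nu=10$. Hence $\Sigma$ is connected, and Theorem \ref{main} shows that it is the Clifford torus up to $SU(3)$.
\end{proof}

\begin{remark}
For a connected link the proof uses only the first term of \eqref{split}, and it does not use embeddedness. Thus $C_{\rm HL}$ is also the only nonflat cone over a closed connected immersed surface which is Legendrian stable in the sense of \cite{H}.
\end{remark}

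\end{document}
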